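\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rmk}[Thm]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\eps{\varepsilon}\def\cK{\mathcal K}\def\cA{\mathcal A}
\def\cW{\mathcal W}\def\cR{\mathcal R}\def\cZ{\mathcal Z}\def\cD{\mathcal D}
\def\bL{\mathbf L}\def\ft{\mathfrak t}\def\fa{\mathfrak a}
\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Entropy and molecular chaos for dilute gases]{Dilute gases out of equilibrium:\\ from the entropy bound to molecular chaos\\ and the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a deterministic gas of hard spheres at low density, we show that the initial entropy bounds all deviations from Boltzmann's collision law, for arbitrary times and in boxes of arbitrary size. We assume that the number of collisions, counted with mild weights, has its expected order of magnitude. Under this assumption, which we do not know how to remove, we derive weak solutions of the Boltzmann equation for large data. We also derive local equilibrium and the Euler equations, with no relation between the density and the Knudsen number. The compressible case requires in addition a moment in velocity.
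\end{abstract}

\maketitle

The noise seen in the fluctuations of a deterministic gas is attributed in \cite{BGSS2} to the instability of the collisions. This paper turns that instability into a method of proof. At the exponential scale, hard spheres are dominated by a gas with random scattering angles, and this comparison remains valid far from equilibrium.

\section{Three descriptions of the gas}

\subsection{The particle system}
Lengths are measured in mean free paths. We consider $N$ spheres of diameter $\eps$ in $\T_L:=(\R/L\Z)^3$, where $L$ is a positive integer and
\[
N=\mu L^3,\qquad \mu:=\eps^{-2}.
\]
The volume fraction is thus of order $\eps$, and the Knudsen number is $1/L$. Throughout the paper $\eps\to0$, and $L$ depends on $\eps$ in an arbitrary way.

The spheres move freely until two of them touch, $x_j=x_i+\eps\omega$, with velocities $(v,v_*)=(v_i,v_j)$ such that $\lambda:=(v-v_*)\cdot\omega>0$. We call this an (incoming) \emph{contact}, with normal $\omega$ and normal velocity $\lambda$. The velocities then become
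\[
(v',v_*')=S_\omega(v,v_*):=(v-\lambda\omega,\ v_*+\lambda\omega).
\]
This flow is defined almost everywhere on the set $\cD$ of configurations without overlap \cite{Ale}. It preserves the restriction to $\cD$ of
\[
\Pi:=\big(L^{-3}M(v)\,dx\,dv\big)^{\otimes N},\qquad M(v):=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]
The initial configuration has a law $\nu_\eps$ on $\cD$, with expectation $\E_\eps$. The relative entropy $H(\nu_\eps|\Pi)$ is conserved.

The restriction of a trajectory to $[0,T]$ consists of free \emph{flights} $e$, of duration $\tau_e$, and of collisions $c$. A collision has a time $t_c$, a contact point $y_c$, and parameters $v_c,v_{c*},\omega_c,\lambda_c$. With $\log_-r:=\max(0,-\log r)$, we define the weighted number of collisions
\begin{equation}\label{K}
\cK_T:=\sum_c\big(1+|v_c|^2+|v_{c*}|^2+\log_-^2\lambda_c\big)+\sum_e\log_-^2\tau_e .
\end{equation}
Kinetic theory predicts that $\cK_T$ is of order $NT$ for $T\geq1$. This will be our standing assumption.

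\subsection{The kinetic level}
The empirical measure and the collision measure are
\[
\pi^\eps_t:=\frac1\mu\sum_i\delta_{(x_i(t),v_i(t))},\qquad
Q^\eps:=\frac1{2\mu}\sum_c\big(\delta_{(t_c,y_c,v_c,v_{c*},\omega_c)}+\delta_{(t_c,y_c,v_{c*},v_c,-\omega_c)}\big).
\]
Since $L$ may diverge, we translate the gas by an independent uniform vector of $\T_L$ and extend it periodically to $\R^3$. A \emph{kinetic limit} is a subsequential limit in law $(f_0,f,Q)$ of $(\pi_0^\eps,\pi_t^\eps dt,Q^\eps)$, for the vague topology. Under the assumptions below, such limits exist, $f_0$ and $f$ are functions, and
\begin{equation}\label{balance}
\la f_0,\varphi(0)\ra+\la f,(\partial_t+v\cdot\nabla_x)\varphi\ra
+\int\big(\varphi(v')+\varphi(v'_*)-\varphi(v)-\varphi(v_*)\big)\,dQ=0
\end{equation}
for $\varphi\in C^1_c([0,T)\times\R^6)$. This is the Boltzmann equation as soon as molecular chaos holds, that is, as soon as $Q$ equals
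\[
Q[f]:=\tfrac12 B\,f(t,x,v)f(t,x,v_*),\qquad B:=\big((v-v_*)\cdot\omega\big)_+ .
\]
For two nonnegative measures, set $\Ent(a|b):=\int(a\log\frac ab-a+b)$, with the value $+\infty$ unless $a\ll b$. We write $\Ent_\square$ when $x$ is restricted to $\square:=[0,1]^3$.

Our main result is that violations of molecular chaos are paid for by the initial correlations.

\begin{Thm}\label{main}
Let $T,K>0$ be arbitrary, and assume that
\begin{equation}\label{hyp}
H(\nu_\eps|\Pi)\leq KN,\qquad \E_\eps\,\cK_T\leq KN .
\end{equation}
Then every kinetic limit satisfies, along the subsequence which defines it,
\begin{equation}\label{ineq}
\E\Big[\Ent_\square(f_0|M)+\Ent_\square\big(Q\,\big|\,Q[f]\big)\Big]\leq\liminf_{\eps\to0}\frac1N H(\nu_\eps|\Pi).
\end{equation}
\end{Thm}

No independence, smallness or regularity is required of $\nu_\eps$, and no solution of the Boltzmann equation is given in advance. The right-hand side does not depend on $T$. Note that \eqref{ineq} is an equality in Loschmidt's experiment: if the velocities of an initially chaotic gas are reversed at time $T$, the second term is the entropy dissipated during $[0,T]$.

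When $L$ is fixed no translation is needed, and we obtain the following.

\begin{Cor}\label{cor}
Let $L$ be fixed, and let $T,K>0$ be arbitrary.
\begin{enumerate}[\rm(i)]
\item Assume that $\pi_0^\eps\to f_0$ in probability, with $f_0$ deterministic, and that $\mu^{-1}H(\nu_\eps|\Pi)\to\Ent(f_0|M)<\infty$. If $\E_\eps\cK_T\leq KN$, then almost surely every limit $f$ solves the Boltzmann equation on $[0,T)$ in the sense of distributions, with datum $f_0$, and $Q=Q[f]\in L^1$.
\item Let $\mathbb P_\eps:=\Pi(\cdot|\cD)$ be the equilibrium measure. For every vaguely closed set $\mathbf F$,
\[
\limsup_{\eps\to0}\frac1\mu\log\mathbb P_\eps\big((\pi_0^\eps,\pi^\eps,Q^\eps)\in\mathbf F,\ \cK_T\leq KN\big)\leq-\inf_{\mathbf F}I .
\]
Here $I:=\Ent(f_0|M)+\Ent(Q|Q[f])$ if $f$ is a function, $Q$ is finite and \eqref{balance} holds, and $I:=+\infty$ otherwise.
\end{enumerate}
\end{Cor}

\subsection{The hydrodynamic level}
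Let now $L\to\infty$, and introduce the macroscopic variables $s=t/L$ and $\xi=x/L\in\T_1$. Given a local Maxwellian $M_s(\xi,v)$ of total mass one, set
\[
h_\eps(s):=\frac1N H\Big(\nu_\eps(sL)\,\Big|\,\big(L^{-3}M_s(x/L,v)\big)^{\otimes N}\Big),
\]
where $\nu_\eps(t)$ is the law at time $t$. For instance $h_\eps(0)=O(\eps)$ if $\nu_\eps$ is this product measure conditioned on $\cD$. We consider the compressible Euler equations for a perfect gas,
\begin{equation}\label{CE}
\begin{gathered}
\partial_s\rho+\nabla\cdot(\rho u)=0,\qquad \rho(\partial_s+u\cdot\nabla)u+\nabla(\rho\theta)=0,\\
(\partial_s+u\cdot\nabla)\theta+\tfrac23\theta\,\nabla\cdot u=0,
\end{gathered}
\end{equation}
and the incompressible Euler equations
\begin{equation}\label{IE}
(\partial_s+u\cdot\nabla)u+\nabla p=0,\qquad\nabla\cdot u=0 .
\end{equation}

\begin{Thm}\label{hydro}
Let $\eps\to0$ and $L\to\infty$ at arbitrary relative rates. Assume that for some $S,K>0$,
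\begin{equation}\label{hyp2}
H(\nu_\eps|\Pi)\leq KN,\qquad\E_\eps\,\cK_{SL}\leq KNL .
\end{equation}
\begin{enumerate}[\rm(i)]
\item {\rm Local equilibrium.} Place the origin of time and space at $(sL,\xi L)$, with $(s,\xi)$ uniform in $[0,S]\times\T_1$. For every limit in law $f$ of the empirical measure, almost surely $f(t,x,\cdot)$ is a Maxwellian (possibly zero) for almost every $(t,x)$.
\item {\rm Incompressible flows.} Let $(u,p)$ be a smooth solution of \eqref{IE} on $[0,S_0]$. For a Mach number $m\in(0,1]$, let $S=S_0/m$ and let $M_s$ be proportional to
\[
\exp\big(m^2p(ms,\xi)-|v-mu(ms,\xi)|^2/2\big).
\]
If $h_\eps(0)\to0$, then $\limsup h_\eps(s)\leq Cm^4$ for all $s\leq S$, where $C$ depends only on $(u,p)$ and $S_0$.
\item {\rm Compressible flows.} Let $(\rho,u,\theta)$ be a smooth solution of \eqref{CE} on $[0,S]$, with $\rho,\theta>0$ and mass one, and let $M_s$ be the corresponding local Maxwellian. Assume in addition that for some $c_0>0$
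\begin{equation}\label{tail}
\int_0^S\E_\eps\sum_ie^{c_0|v_i(sL)|}\,ds\leq KN .
\end{equation}
If $h_\eps(0)\to0$, then $h_\eps(s)\to0$ for all $s\leq S$.
\end{enumerate}
\end{Thm}

By the entropy inequality, the empirical momentum in (ii) is $mu+O(m^2)$, and the empirical mass, momentum and energy in (iii) converge to those of $(\rho,u,\theta)$. As the rates are arbitrary, the theorem covers every power law between $N$ and the diameter for which $\eps\to0$ and $L\to\infty$. By a diagonal argument it also covers the limit $N\to\infty$ at fixed density, followed by the low density limit.

\begin{Rmk}\rm
The bound on $\cK$ holds at equilibrium. The first sum in \eqref{K} is computed by stationarity. For the second one, look at the time when the shorter of the two flights entering a collision is created. The partner then lies in a tube of volume $O(\eps^2\tau|v-v_*|)$, so that $O(\tau NT)$ flights are shorter than $\tau$ on average.

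Out of equilibrium we have not been able to propagate this bound. Theorem~\ref{hydro} and Corollary~\ref{cor}(i) are therefore conditional results. They show that the kinetic description, and local equilibrium, can only fail through the divergence of the mean weighted collision frequency. Our proofs give no rate, and hence no access to viscosity.
\end{Rmk}

\section{Molecular chaos for long times: earlier results, and outline of the proof}

\subsection{Expansions of the dynamics}
The Boltzmann equation was derived for short times by Lanford \cite{Lan}, and on the lifespan of a regular solution by Deng, Hani and Ma \cite{DHM1}. Fluctuations and large deviations were obtained for short times in \cite{BGSS1}, and a central limit theorem on the regular lifespan in \cite{OAI}. These works require no a priori bound on the particle dynamics. In return, their hydrodynamic consequences concern very slowly growing boxes. In \cite{BGSS2}, $L$ is at most a triple logarithm of $N$, and \cite{DHM2} requires $L\ll(\log|\log\eps|)^{1/2}$. We refer to \cite{PS} for a discussion of the gap between this regime and the hydrodynamic limit.

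\subsection{Entropy methods}
The relative entropy method \cite{Yau} is insensitive to the size of the box, but it needs a proof of local equilibrium. In \cite{OVY} this is achieved by adding noise to the dynamics, and large velocities are handled by modifying the kinetic energy. In \cite{NY} ergodicity is assumed, together with a bound of the same nature as \eqref{tail}. For dilute hard spheres, Theorem~\ref{hydro} replaces the noise and the ergodic hypothesis by \eqref{hyp2}.

The functional $I$ comes from stochastic collision models \cite{Leo,Rez,Bou}; see \cite{BBBO,Hey} for its formulation in terms of $Q$. For Kac's walk, entropy inequalities involving $Q$ are used to derive the homogeneous Boltzmann equation in \cite{BBO}.

\subsection{Outline of the proof of Theorem~\ref{main}}
Tilt the scattering direction of a collision by an angle $\sigma$, with $\eps\ll\sigma\ll1$. If the initial data are kept fixed, the outgoing particles are displaced by $\sigma\gg\eps$ and meet new partners. If instead the collision graph and the positions at times $0$ and $T$ are kept fixed, the tilt is absorbed by displacements of order $\eps\sigma\ll\eps$, and the spheres still avoid each other. The proof uses both facts.

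Section~\ref{S3} uses the second fact to dominate the true dynamics by a dynamics with independent tilts. It rests on the convexity of the action, a classical feature of dispersing billiards \cite{Sin,BFK}, which has been used to shadow collision chains in \cite{Bol,FKM}. What we need in addition is a comparison of measures, with an error $e^{o(N)}$.

Section~\ref{S4} discards a small fraction of the collisions. Section~\ref{S5} uses the first fact to show that a tilted particle sees Poisson obstacles. Section~\ref{S6} sums over collision graphs, and Section~\ref{S7} contains the applications.

We shall often use the entropy inequalities
\begin{equation}\label{ent}
\E_\nu X\leq H(\nu|\Pi)+\log\E_\Pi e^X,\qquad \nu(E)\leq\frac{H(\nu|\Pi)+1}{\log(1/\Pi(E))}\,\cdot
\end{equation}
In Sections~\ref{S3}--\ref{S6}, $\cK:=\cK_T$ and constants may depend on $T$ and $K$, but never on $L$ or $\eps$. By convexity of the entropy we may assume that $\nu_\eps$ is translation invariant.

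\section{Comparison with a random dynamics}\label{S3}

\subsection{Pseudo-trajectories}
Let $\sigma$ be the largest power of $2$ below $\eps^{1/20}$. Let $\varrho$ be the normalized Haar measure on the rotations of angle at most $\sigma$.

A \emph{pseudo-trajectory} consists of $N$ continuous, piecewise affine paths on $[0,T]$, lifted to $\R^3$. The paths are allowed to overlap. Their velocities change at finitely many vertices, of three kinds.
\begin{itemize}
\item At an \emph{exact collision}, two particles are in contact with normal $\omega$, and $S_\omega$ is applied.
\item At a \emph{tilted collision}, they are in contact with normal $R\omega$ for some rotation $R$, and $S_\omega$ is applied.
\item At a \emph{break}, one particle takes an arbitrary new velocity $v$, at a dyadic time $j2^{-n}$.
\end{itemize}
The \emph{graph} lists the successive vertices of each particle, with their kinds, the partners, the vectors of $L\Z^3$ involved in the contacts, and the pairs $(n,j)$. Given the graph, a pseudo-trajectory is determined by the initial configuration $Z(0)$, the rotations and the new velocities. We endow pseudo-trajectories with the (unnormalized) measure
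\[
\mathbf m:=\sum_{\rm graphs}\Pi(dZ(0))\prod_{\rm tilted}\varrho(dR_c)\prod_{\rm breaks}\varpi(n,j,v)\,dv,
\]
where $\varpi$ is the probability density proportional to $4^{-n}(1+|v|)^{-4}$.

For a true collision, let $\rho_c$ be the minimum of $1$, $\lambda_c$, $(|v_c|^2+|v_{c*}|^2)^{-1/2}$ and the durations of the four adjacent flights. Then
\begin{equation}\label{rho}
\sum_c(1+\log^2\rho_c)\leq C\cK .
\end{equation}
Fix a small absolute constant $a>0$, and call $c$ \emph{singular} if $\rho_c<\eps^a$.

\begin{Prop}\label{shadow}
Suppose that in each trajectory $Z$ a set of nonsingular collisions is selected, with at most $C\mu$ of them in each unit cube. For $\eps$ small, one can associate with $Z$ a random pseudo-trajectory $\tilde Z$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The graph of $\tilde Z$ is that of $Z$, except that the selected collisions are tilted and each singular collision is replaced by two breaks.
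\item For a flight $e$, let $d_e$ be the largest of the displacements of its ends in space-time, the change in its velocity, and the distance between the two versions of the particle during the flight of $\tilde Z$. All the $d_e$, and the changes in the contact normals, are at most $\sqrt\sigma$. At most $\sqrt\sigma(N+\cK)$ flights have $d_e>\eps\sqrt\sigma$.
\item For every function $\Psi\geq0$,
\[
\E_\Pi\Big[{\bf 1}_{\cD}\,e^{-C(N+\cK)/|\log\eps|}\,\Psi(\tilde Z)\Big]\leq\int\Psi\,d\mathbf m .
\]
\end{enumerate}
\end{Prop}

\subsection{Proof of Proposition~\ref{shadow}}
We write $X\lesssim Y$ for $X\leq C\eps^{-C'a}Y$, with $C'$ an absolute constant.

\medskip\noindent{\bf Step 1. Boundary coordinates.}
Fix a graph and the rotations, with $R_c={\rm Id}$ at exact collisions. Let $X$ be the list of the positions at time $0$, at time $T$ and at the breaks. Describe a collision by $q_c=(t_c,y_c,\omega_c)$, the two particles being at $y_c\mp\eps R_c\omega_c/2$ up to the prescribed lattice vector. Joining these points by segments defines the velocities. Pseudo-trajectories are then the solutions of
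\[
F_c(X,q):=\hbox{outgoing velocities}-S_{\omega_c}(\hbox{incoming velocities})=0 .
\]
Consider the map which sends $(X,q)$ to $Z(0)$, the $F_c$ and the velocities after the breaks. It is injective when times are ordered and contacts are incoming. Its Jacobian is
\[
\prod_e\tau_e^{-3}\prod_c\eps^2\lambda_c,
\]
where $\lambda_c$ is the normal velocity at contact. To see this, trade in chronological order the velocity of each flight for its endpoint. This gives $dv=\tau^{-3}dx$ at a break or at time $T$, and $dv\,dv_*=\tau^{-3}\tau_*^{-3}\eps^2\lambda\,dt\,dy\,d\omega$ at a collision.

Hence near a nondegenerate zero of $F$, the density of $\mathbf m$ with respect to $dX\prod\varrho(dR_c)$ is
\begin{equation}\label{dens}
\frac{\prod_e\tau_e^{-3}\prod_c\eps^2\lambda_c}{|\det D_qF|}\ \prod_i\frac{M(v_i(0))}{L^3}\ \prod_{\rm breaks}\varpi .
\end{equation}
The same formula, without tilts or breaks, describes $\Pi$ on true trajectories.

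\medskip\noindent{\bf Step 2. Convexity of the action.}
For the graph of a true trajectory and fixed $X$, let $\cA(q):=\frac12\sum_e\tau_e|v_e|^2$. The derivatives of $\cA$ in $t_c$ and $y_c$ are the jumps of energy and momentum, up to sign. Its derivative in $\omega_c\in\R^3$ is $\pm\eps/2$ times the jump of the relative velocity, and equals $-\eps\lambda_c\omega_c$ at the true trajectory.

The true trajectory is therefore a critical point of $\cA+\frac\eps2\sum_c\lambda_c(|\omega_c|^2-1)$, where the $\lambda_c$ are frozen. This function is convex, because $(x,t)\mapsto|x|^2/t$ is convex for $t>0$. On the tangent space to the constraints $|\omega_c|=1$, the Hessian is
\[
\Hess(\delta q)=\sum_e\frac{|\xi_e^+-\xi_e^-|^2}{\tau_e}+\eps\sum_c\lambda_c|\delta\omega_c|^2,
\]
where $\xi_e^\mp:=\delta x-v_e\,\delta t$ is evaluated at the beginning and at the end of $e$.

Interpolate $\xi_e$ affinely along each flight, to obtain $\Xi(t)\in\R^{3N}$ with $\Xi(0)=0$. At a collision $|\Xi|^2$ jumps by $-2\eps\lambda_c\,\delta t_c\,\omega_c\cdot\delta\omega_c=0$. Thus $|\Xi(t)|^2\leq T\Hess(\delta q)$, and
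\[
\sum_e\tau_e|\xi_e^+|^2\leq C\Hess(\delta q).
\]
For the two flights entering $c$ we have
\[
(\xi_*^+-\xi^+)\cdot\omega_c=\lambda_c\delta t_c,\qquad \xi^++\xi_*^+=2\delta y_c-(v_c+v_{c*})\delta t_c .
\]
It follows that
\begin{equation}\label{coer}
C\Hess(\delta q)\geq\sum_c\rho_c^5\big(\delta t_c^2+|\delta y_c|^2\big)+\eps\sum_c\rho_c|\delta\omega_c|^2 .
\end{equation}
Consequently \emph{the graph and $X$ determine the true trajectory}. Indeed two such trajectories both minimize $\cA$ under the constraints, hence both minimize the convex function above. They have the same $\omega_c$ by strict convexity in these variables, and then coincide by \eqref{coer}.

The gradient $\nabla_{q_c}\cA$ depends only on $\omega_c$ and the four adjacent velocities, and vanishes when $F_c=0$. So at the true trajectory
\begin{equation}\label{gam}
\Hess={\rm diag}(U_c)\,D_qF,\qquad|\det U_c|=\eps^2\lambda_c,
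\end{equation}
where $U_c$ is the derivative of $\nabla_{q_c}\cA$ in the outgoing velocities. Once its two $\omega$-rows are divided by $\eps$, $U_c$ and its inverse are bounded by a power of $1/\rho_c$.

Let $D^\circ$ be the block of $D_qF$ indexed by the nonsingular collisions. Each of its rows and columns has a bounded number of nonzero entries, all $\lesssim1$. In the corresponding block of $\Hess$, divide the $\omega$-rows by $\eps$. Up to an error $\lesssim\eps$, the result is block triangular in the variables $(t,y)$ and $\omega$, with entries $\lesssim1$. Its diagonal blocks are the Hessian in $(t,y)$ and ${\rm diag}(\lambda_c)$. By \eqref{coer},
\begin{equation}\label{inv}
\|(D^\circ)^{-1}\|_{\ell^2\to\ell^2}\lesssim1 .
\end{equation}

\medskip\noindent{\bf Step 3. Construction of $\tilde Z$.}
Draw independent rotations with law $\varrho$ at the selected collisions. For a singular collision set $r_c:=(\eps\rho_c)^{10}$. Round $t_c$ to a dyadic grid of mesh comparable to $r_c$. Draw the positions of the two breaks uniformly in the balls of radius $r_c$ around the true positions. Keep the positions at times $0$ and $T$. It remains to solve $F_c=0$ at the nonsingular collisions.

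To obtain bounds uniform in $L$ we use exponential weights, as in \cite{CT}. Set
\[
\|w\|_*:=\sup_{y\in\T_L}\Big(\sum_ce^{-2\gamma\,{\rm dist}(y_c,y)}|w_c|^2\Big)^{1/2}\geq\sup_c|w_c| .
\]
Adjacent nonsingular collisions are at distance $\lesssim1$, so conjugating $D^\circ$ by the weight changes it by $\lesssim\gamma$. For a suitable $\gamma\gtrsim1$, \eqref{inv} therefore holds for $\|\cdot\|_*$.

Evaluate $F$ at the true $q$, with the new rotations and breaks. It is $\lesssim\eps\sigma$ at the selected collisions and their neighbours, and $\lesssim\eps^{10}$ elsewhere. By the hard core condition, a unit cube contains $\lesssim\eps^{-3}$ nonsingular collisions. Hence
\[
\|F\|_*\lesssim\sqrt\mu\,\eps\sigma=\sigma,\qquad\|F\|_{\ell^2}^2\lesssim\eps^2\sigma^2\cK .
\]
As long as $\|\tilde q-q\|_*\lesssim\sigma$, the derivative of $F$ differs from $D^\circ$ by $\lesssim\sigma$ in both norms. If $a$ is small, the contraction principle provides a nondegenerate zero $\tilde q$ with
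\[
\|\tilde q-q\|_*\lesssim\sigma,\qquad\|\tilde q-q\|^2_{\ell^2}\lesssim\eps^2\sigma^2\cK .
\]
A flight with no nonsingular end has $d_e=O(\eps^{10})$. So $\sup_e d_e\lesssim\sigma$ and $\sum_ed_e^2\lesssim\eps^2\sigma^2(N+\cK)$. Times remain ordered and contacts remain incoming. This proves (i) and (ii).

\medskip\noindent{\bf Step 4. Comparison of the densities.}
By \eqref{coer}, the Schur complement of $\Hess$ on the singular variables has determinant at least $\prod_{\rm sing}(\eps\rho_c)^C$. By \eqref{gam},
\[
|\det D_qF|\geq|\det D^\circ|\prod_{\rm sing}(\eps\rho_c)^C .
\]
Now pass from $Z$ to $\tilde Z$. Each $\tau_e$, each nonsingular $\lambda_c$ and each $M(v_i(0))$ has a relative change $\lesssim\sigma$. By \eqref{inv}, $\log|\det D^\circ|$ changes by $\lesssim\sigma\cK$. The factors $\varpi$ and the volumes of the balls are at least $(\eps\rho_c)^C$.

Finally we bound the multiplicity of $Z\mapsto\tilde Z$. By Step 2, $\tilde Z$ determines $Z$ once the breaks are paired. By (ii) and the hard core condition, each break has at most $C\eps^{-3}$ possible partners.

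Comparing the two expressions \eqref{dens}, we lose at most the factor
\[
\exp\Big(\sqrt\sigma(N+\cK)+C\sum_{\rm sing}\log\frac1{\eps\rho_c}\Big)\leq\exp\frac{C(N+\cK)}{|\log\eps|}\,,
\]
where we used \eqref{rho} and $\log(1/\rho_c)\geq a|\log\eps|$. This proves (iii). \qed

\section{Selection of the collisions}\label{S4}

\subsection{Parameters and definitions}
We use seven parameters. The limits are always taken in the order
\begin{equation}\label{order}
\eps\to0,\quad\ell\to0,\quad J\to\infty,\quad\eta\to0,\quad\vartheta\to0,\quad D\to\infty,\quad A\to\infty,\quad\delta\to0 .
\end{equation}
We write $X=o_*(N)$ if the corresponding iterated upper limit of $N^{-1}\E|X|$ vanishes. The parameters $\delta,\vartheta,\ell$ are powers of $2$. The last interval of a time grid may be shorter than the others.

A point $z=(x,v)$ is identified with the \emph{line} $t\mapsto x+tv$, $t\in[0,T]$. The line is \emph{slow} if $|v|\leq1/\delta$. The space of lines is divided into cubic \emph{cells} of side $\ell$. Let $\bL_k$ be the list of the $N$ lines followed by the true particles at time $t_k:=k\delta$. Since free transport preserves $\Pi$, the law of $\bL_k$ has entropy at most $KN$.

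A line of $\bL_k$ is \emph{proper} if its speed is at most $1/(3\delta)$, its cell contains at most $A\mu\ell^6$ lines of $\bL_k$, and its distance to the boundary of this cell is at least $\sqrt\sigma$.

\smallskip\noindent\emph{Sources and rounds.}
A \emph{source} of layer $k\geq1$ is a collision such that $\rho_c\geq3\delta$, $t_{k-1}+2\sqrt\sigma<t_c<t_k-2\sqrt\sigma$, and both outgoing lines are proper in $\bL_k$. A source of layer $0$ is a particle whose first flight lasts at least $3\delta$ and is proper in $\bL_0$. Flights issued from sources are called \emph{fresh}. There are at most $N$ of them in each layer.

Assign to each layer and each set of one or two labels a uniform colour in $\{1,\dots,J\}$, independently of everything else. The \emph{round} of a source, and of its flights, is the pair (layer, colour). Rounds are ordered lexicographically.

We apply Proposition~\ref{shadow}, selecting the sources of the layers $k\geq1$.

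\smallskip\noindent\emph{Fans.}
The \emph{fan} of a source of $\tilde Z$ is the law of its outgoing lines when the incoming lines are fixed and $R_c$ has law $\varrho$. The \emph{central lines} $\bar z_e=(\bar x_e,\bar v_e)$ are obtained for $R_c={\rm Id}$. We write $\bar x_e(t):=\bar x_e+t\bar v_e$, and we let $n_e$ be the direction of the relative velocity of the two central lines.

In a fan, the starting point of a flight is fixed. Its velocity lies on a sphere whose normal at $\bar v_e$ is $n_e$. It belongs to a cap of radius $C_\delta\sigma$, on which its density is at most $C_\delta\sigma^{-2}$.

In layer $0$, the fan is obtained by fixing the velocity and taking the initial position uniform in its cube of a grid of mesh $\sigma$. The central line starts from the centre of this cube.

\smallskip\noindent\emph{Cut-off functions.}
Divide space-time into boxes of side $\sigma$. A box is \emph{crowded} if more than $D\mu\sigma^3$ slow lines of the lists $\bL_k$ pass within distance $2A\sigma$ of it. A fresh flight of layer $k$ is \emph{active} at time $t$ if $t\geq t_k+\delta$ and if, at the last time of $\sigma\Z$ before $t$, its central line is not in a crowded box. With $\chi(r):=\min(1,(r-1)_+)$, set
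\[
\chi_e(t,v_*,\omega):={\bf 1}_{e\ {\rm active\ at}\ t}\ \chi\big(D(\bar v_e-v_*)\cdot\omega\big)\,\chi\big(D|(\bar v_e-v_*)\cdot n_e|\big)\,\chi(3-\delta|v_*|).
\]
The factor involving $n_e$ is omitted in layer $0$.

\smallskip\noindent\emph{Retained collisions.}
A collision is \emph{retained} if it satisfies the following three conditions.
\begin{enumerate}[(R1)]
\item One has $\rho_c\geq3\delta$. Both incoming flights are fresh, have $d_e\leq\eps\sqrt\sigma$, and belong to different rounds. The flight of the later round is called the \emph{projectile}, and the other one the \emph{target}.
\item If $e$ is the projectile, then $\chi_e=1$ at the corresponding contact of $\tilde Z$.
\item The true line of the projectile, of layer $k$, passes within distance $2\eps$ of at most $D$ slow lines of $\bL_k$.
\end{enumerate}
A flight is \emph{retained} if it enters a retained collision, or if it is fresh, reaches time $T$ and has $d_e\leq\eps\sqrt\sigma$. The true, perturbed and central lines of a retained flight are at mutual distance at most $C_\delta\sigma$, so they lie in the same cell. Since $A$ is large compared with $C_\delta$,
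\begin{equation}\label{sparse}
\begin{gathered}
\hbox{if a retained flight $e$ is active at time $t$, at most $D\mu\sigma^3$}\\
\hbox{retained flights $e'$ satisfy $|\bar x_{e'}(t)-\bar x_e(t)|\leq A\sigma$.}
\end{gathered}
\end{equation}

\subsection{Most flights are retained}

\begin{Lem}\label{few}
The number of flights which are not retained is $o_*(N)$. So is the number of particles at time $0$, and of collisions, which are not sources.

Let $\Theta$ be the total time that retained flights spend inactive after their respective times $t_k+\delta$. Then $\limsup_\eps N^{-1}\E\Theta\to0$ as $D\to\infty$, for fixed $A,\delta$ and uniformly in the other parameters.
\end{Lem}

\begin{proof}
We start with a general remark. Consider at most $e^N$ properties of $j\leq3$ lines, each of $\Pi$-probability at most $pN^{1-j}$. The $\Pi$-probability that one of them holds for $n$ disjoint $j$-tuples is at most $e^N(pN)^n/n!$. By \eqref{ent}, the largest number of such disjoint tuples in $\bL_k$ has expectation $o(N)$ as $p\to0$.

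In the applications below, each line belongs to a bounded number of the relevant tuples. A fixed fraction of these tuples can thus be chosen disjoint.

By \eqref{rho}, at most $C\cK/\log^2(3\delta)$ collisions have $\rho_c<3\delta$. Fast initial particles are controlled by the energy, whose mean is $O(N)$ by \eqref{ent}.

The cells containing more than $A\mu\ell^6$ lines have total volume at most $L^3/A$. There are $e^{o(N)}$ unions of slow cells. The remark with $j=1$ therefore controls the improper lines. With $j=2$ it controls the collisions too close to a time $t_k$. This settles the statement on sources.

Flights with $d_e>\eps\sqrt\sigma$ are controlled by Proposition~\ref{shadow}. Two distinct sources have the same round with probability at most $1/J$. If two flights from the same source collide, their relative velocity points within $C_\delta\eps$ of one of finitely many lattice directions, and the remark applies with $j=2$. This settles (R1).

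A slow line passes near at most $C_A/\sigma$ boxes. The $C_\delta\sigma$-neighbourhood of the crowded boxes therefore has volume at most $C_AL^3/D$, and there are $e^{o(N)}$ possible such sets. The remark with $j=2$ and $p=C_A/D$ controls the collisions in this set. With $j=1$ it controls the lines which spend a time larger than $D^{-1/2}$ in it, which gives the bound on $\Theta$.

The only other way for (R2) to fail is that $|(\bar v_e-v_*)\cdot n_e|<2/D$. Apply the remark to the projectile, the other flight of its source, and the target. These three lines of $\bL_k$ have two encounters and satisfy one condition on velocities, so $p=C_\delta/D$.

For (R3), expose the lines by increasing labels under $\Pi$. The mean number of earlier slow lines approached by a slow line is at most $C_\delta$. So this number exceeds $D/3$ with conditional probability at most $C_\delta/D$. By \eqref{ent}, on average at most $C_\delta N/\log D$ lines have this property under $\nu_\eps$. Repeating the argument with decreasing labels completes the proof.
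\end{proof}

\section{Poisson statistics of the obstacles}\label{S5}

We show that, seen from most fans, any subset of $\bL_k$ looks like a Poisson process. This relies only on the entropy bound at time $t_k$. In this section, constants may depend on all the parameters except $\ell$ and $\eps$.

Fix a layer $k$ and a finite set of marks, independent of $\ell$ and $\eps$. A \emph{test family} is any family of fans of layer $k$, with the geometry of Section~\ref{S4}. In each fan $c$ we keep one or two lines $e$, and at most $N$ lines in all. Each of these lines carries weights $\beta_e^m(t,v_*,\omega)\in[0,1]$, indexed by the marks. The weights are constant in $t$ on the intervals of the grid $\sigma\Z$, and $C$-Lipschitz in $(v_*,\omega)$. We require that wherever $\beta_e^m\neq0$,
\[
t\geq t_k+\delta,\qquad|v_*|\leq2/\delta,\qquad(\bar v_e-v_*)\cdot\omega\geq1/D,\qquad|(\bar v_e-v_*)\cdot n_e|\geq1/D
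\]
(the last condition only if $k\geq1$), and that at most $D\mu\sigma^3$ central lines of the family are within distance $A\sigma$ of $\bar x_e(t)$ at time $t$.

A \emph{set of obstacles} is obtained by giving marks $m_j$ to some lines $z_j$ of $\bL_k$, at most $C\mu\ell^6$ in each cell, and by moving each of them by at most $C\eps\sqrt\sigma$.

For a cell $\fa$, let
\[
\bar\kappa_e(\beta,\fa):=\frac1{\mu\ell^6}\int\big((\bar v_e-v_*)\cdot\omega\big)_+\,\beta(t,v_*,\omega)\,{\bf 1}_\fa(\bar x_e(t)-tv_*,v_*)\,dt\,dv_*\,d\omega .
\]
Denote by $\E_c$ the average over the fan $c$, and by $\fa(z)$ the cell of $z$. Define
\[
P_c:=\E_c\prod\big(1-\beta_e^{m_j}\big),\qquad \Lambda_c:=\sum_j\sum_{e\in c}\bar\kappa_e\big(\beta_e^{m_j},\fa(z_j)\big).
\]
The product runs over all contacts between a line $e$ of the fan and an obstacle $j$. Each weight is evaluated at the time of the contact, the velocity of the obstacle and the normal. Note that $\Lambda_c\leq C$.

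\begin{Prop}\label{poisson}
With the supremum taken over all test families and all sets of obstacles,
\[
\lim_{\ell\to0}\limsup_{\eps\to0}\frac1N\,\E_\eps\Big[\sup\sum_c\big|P_c-e^{-\Lambda_c}\big|\Big]=0 .
\]
\end{Prop}

\begin{proof}
The sum is at most $N$. By \eqref{ent}, it is enough to prove the following for all $\zeta,K'>0$: if $\ell$ and then $\eps$ are small, the supremum exceeds $\zeta N$ with $\Pi$-probability at most $e^{-K'N}$.

\medskip\noindent{\bf Step 1. Reduction to a fixed family.}
Group the fans according to the cubes of side $\sigma$, in the space of lines, which contain their central lines. There are at most $CL^3\sigma^{-12}$ groups. Distribute each group equally among $n:=\lfloor1/\eps\rfloor$ subfamilies. This leaves out at most $CnL^3\sigma^{-12}=o(N)$ fans. It remains to bound $n\sum_c|P_c-e^{-\Lambda_c}|$ for a single subfamily. A subfamily has at most $N/n$ elements, and satisfies the density condition with radius $A\sigma/2$ and bound $D\mu\sigma^3/n$.

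Fix $\eta'>0$. We describe a fan by its geometric parameters up to $\eps^2$, its weights up to $\eta'$, and the grid intervals on which its weights are not all zero, which we call active. This takes at most $L^3e^{C_{\eta'}/\sigma}$ values. Since $N/n\geq L^3$ and $n\sigma\to\infty$, the unordered subfamilies fall into $e^{o(N)}$ classes.

Choose a representative in each class, and a sign $\varsigma_c$ for each of its fans. There are at most $e^{CN}$ assignments of marks to labels. By a union bound, we may fix the representative, the signs and the marks. The lines $z_1,\dots,z_N$ are then independent under $\Pi$.

\medskip\noindent{\bf Step 2. A pointwise bound.}
Let $z=(x,v)$ be a line with $|v|\leq3/\delta$, and with $|(\bar v_e-v)\cdot n_e|\geq1/(2D)$ if $k\geq1$. We claim that the line $e$ passes within distance $2\eps$ of $z$, after time $t_k+\delta/2$, with probability at most $C\eps^2/\sigma^2$.

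In layer $0$ this is the relative volume of a tube in a cube. For $k\geq1$, the velocities which aim at $z$ from the starting point of $e$ lie on finitely many straight lines through $v$. These are transverse to the cap, which proves the claim.

Such an encounter forces the central line to be within $C_\delta\sigma$ of $z$. On each grid interval, this happens for at most $D\mu\sigma^3/n$ active lines. For any interval $I$ with $|I|\geq\sigma$, we get
\begin{equation}\label{sup}
n\sum_e{\rm Prob}\big(\hbox{such an encounter in $I$, within $\eps$ of an active time}\big)\leq C|I| .
\end{equation}

\medskip\noindent{\bf Step 3. Removing the perturbations.}
Let $\kappa_{c,j}$ be the sum of the weights over the contacts between the representative fan $c$ and the unperturbed line $z_j$. Let $\bar\kappa_{c,j}$ be the $j$-th term of $\Lambda_c$. Both are zero if $j$ has no mark. Let $\tilde\kappa_{c,j}$ be the quantity $1-\prod(1-\beta)$ for the obstacle $j$, computed with any subfamily in the class and any allowed perturbation. We claim that
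\begin{equation}\label{osc}
n\sum_c\E_c|\tilde\kappa_{c,j}-\kappa_{c,j}|\leq O_j(z_j),\qquad O_j\leq C,\qquad\E_\Pi O_j\leq C\eta'+o(1),
\end{equation}
for some deterministic functions $O_j$.

The uniform bound is \eqref{sup}. Contacts with nonzero weight have normal velocity at least $1/(2D)$, so they persist under the perturbation. Their weights change by $O(\eta'+\sqrt\sigma)$, unless they occur within $\eps$ of a grid time. For each fan, this exception concerns a set of lines $z$ of measure $o(\eps^2)$.

The lines with two contacts also have measure $o(\eps^2)$. Indeed, contacts separated by a time at least $\iota$ give a measure $O(\eps^4\iota^{-3})$. Closer contacts require the two lines of the fan to be at distance $O(\iota)$, which lasts a time $O(\iota)$ and gives a measure $O(\iota\eps^2)$. This proves \eqref{osc}.

Within a class, $\Lambda_c$ varies by at most $C\eta'+o(1)$. Now set
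\[
Y_{c,j}:=\varsigma_c\prod_{i<j}(1-\kappa_{c,i})_+\,e^{\bar\kappa_{c,i}} .
\]
It depends on the point of the fan and on $z_1,\dots,z_{j-1}$. It is bounded whenever the marks define a set of obstacles, and we truncate it so that it is always bounded. As $\bar\kappa_{c,j}=o(1)$, a telescopic sum gives
\begin{equation}\label{tele}
n\sum_c\varsigma_c\big(P_ce^{\Lambda_c}-1\big)\leq\sum_j\big(|G_j-\bar G_j|+CO_j\big)(z_j)+C\eta'N+o(N),
\end{equation}
where
\[
G_j(z_j):=n\sum_c\E_c[Y_{c,j}\kappa_{c,j}],\qquad\bar G_j(z_j):=n\sum_c\E_c[Y_{c,j}]\,\bar\kappa_{c,j} .
\]
For the right choice of signs, the left-hand side of \eqref{tele} bounds $n\sum_c|P_c-e^{-\Lambda_c}|$.

By \eqref{sup}, $|G_j|\leq C$. The lines in contact with a given line are parametrized by $dz=\eps^2B\,dt\,dv_*\,d\omega$. Since a fan has width $O(\sigma)$, it follows that $\bar G_j$ is the average of $G_j$ on cells, up to a uniform error $o(1)$.

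\medskip\noindent{\bf Step 4. Compactness.}
Condition on $z_1,\dots,z_{j-1}$. Split $G_j=\sum_IG^I$ according to the time of the contact, with intervals $I$ of length $\iota$. By \eqref{sup}, $|G^I|\leq C\iota$.

Let $I$ and $I'$ be distinct and not adjacent. A line which has a contact with one given line during $I$, and with another one during $I'$, is determined by the two times and the two normals, up to finitely many windings. In these variables
\[
dz=\eps^4BB'\,|t-t'|^{-3}\,dt\,d\omega\,dt'\,d\omega' .
\]
We use this to compute $\int G^I(z+y)G^{I'}(z+y')\,dz$. The shifts $y,y'$ enter only through the velocity at which $B\beta$ and $B'\beta'$ are evaluated. So the integrand is Lipschitz in $(y,y')$, with constant $C\eps^4\iota^{-4}$.

By the density condition, there are at most $CL^3(\mu/n)^2$ pairs of lines at bounded distance which are active at the times $t$ and $t'$. The factors $Y_{c,j}$ are bounded and do not depend on $z$. Summing over $I$ and $I'$, we obtain
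\[
L^{-3}\int|G_j(z+y)-G_j(z)|^2\,dz\leq C\iota+C|y|\iota^{-4} .
\]
Take $\iota=\ell^{1/5}$. The conditional mean of $|G_j-\bar G_j|(z_j)$ is then at most $C\ell^{1/10}+o(1)$.

The terms of the sum in \eqref{tele} are thus nonnegative, adapted and bounded by $C$. Their conditional means are as small as we wish when $\eta'$ and $\ell$ are small. The exponential Chebyshev inequality gives the required bound.
\end{proof}

\section{Proof of the entropy inequality}\label{S6}

Fix a finite set $\Phi\ni(0,0)$ of pairs of Lipschitz functions $g(x,v)$ and $\phi(t,x,v,v_*,\omega)$. They have compact support in the velocities, and in the interior of $\square$. Each $\phi$ is invariant under $(v,v_*,\omega)\mapsto(v_*,v,-\omega)$. Choosing an element of $\Phi$ in each unit cube defines a pair on $\T_L$, still denoted by $(g,\phi)$. We write
\[
\phi_e(t,v_*,\omega):=\phi(t',\bar x_e(t'),\bar v_e,v_*,\omega),
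\]
where $t'$ is the last time of $\sigma\Z$ before $t$.

Divide $[0,T]$ into \emph{slabs} of length $\vartheta$, numbered $s=1,\dots,\bar s$. For a retained flight, let $s_e$ be the slab in which it ends in $\tilde Z$, with $s_e:=\bar s+1$ if it reaches $T$. Its \emph{type} $\ft$ is the pair (round, cell). Let $n_{\ft,s}\leq A\mu\ell^6$ be the number of retained flights of type $\ft$ with $s_e\geq s$. Let $u_{\ft,s}$ be the number of targets of type $\ft$ with $s_e=s$.

With sums over the types $\ft$ whose round precedes that of $e$, define
\[
p_{e,s}:=\eta+\sum_\ft n_{\ft,s}\,\bar\kappa_e({\bf 1}_s\chi_ee^{\phi_e},\ft),\qquad
\Lambda_e:=\sum_{s\leq s_e-2}\ \sum_\ft n_{\ft,s+2}\,\bar\kappa_e({\bf 1}_s\chi_e,\ft).
\]
Here ${\bf 1}_s$ is the indicator function of the slab $s$, and $\bar\kappa_e$ is evaluated at the cell of $\ft$.

\subsection{Summation over the graphs}
Fix the colours and a small $\alpha>0$. We reconstruct $\tilde Z$ by a succession of choices, each of which carries a weight. Given the previous choices, the weights of a discrete choice will have sum at most one. For a continuous variable, they will have integral at most one against the corresponding factor of $\mathbf m$. Inconsistent sequences of choices are abandoned.

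Let $\cW$ be the product of the weights. By induction on the number of choices,
\[
\int\sum_{\rm choices}\cW\,d\mathbf m\leq1 .
\]
Evaluate $\cW$ on the choices which correspond to the definitions of Section~\ref{S4}. Proposition~\ref{shadow}(iii) and \eqref{ent} then yield
\begin{equation}\label{W}
\E\log\cW\leq H(\nu_\eps|\Pi)+o(N).
\end{equation}
The choices are as follows, in chronological order.

\smallskip\noindent{\bf (a) Test functions and initial data.}
Choose $(g,\phi)$ with weight $|\Phi|^{-L^3}$. In \eqref{W}, this pair may therefore depend on the whole trajectory.

For each particle, choose its initial velocity and its cube of side $\sigma$, with weight proportional to $e^{g}$ at the centre of the cube. The exact position is revealed at once, with weight one, unless the particle is a source.

\smallskip\noindent{\bf (b) Labels.}
Declare whether each particle at time $0$, and each collision when it occurs, is a source. Declare each new flight to be retained, or to be of one of four other kinds: reaching $T$, ending at a break, tame or wild. The flights entering a nonsingular collision which is not retained are \emph{tame} if both have $d_e\leq\eps\sqrt\sigma$, and \emph{wild} otherwise.

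The answers ``source'' and ``retained'' have weight $1-\alpha$. Every other answer has weight $\alpha/4$.

\smallskip\noindent{\bf (c) Flights which are not retained.}
A break is drawn from $\varpi$, with weight one. A tame or wild flight chooses an integer $j\geq1$, with weight $1/(2j^2)$. It then ends at its $j$-th contact, of normal velocity at least $\eps^a/2$, with a flight of the same kind. Ties are broken by labels.

The outgoing lines of a source of layer $k$ are only revealed at time $t_k$, and their earlier contacts are not counted. This is possible because fresh flights do not end before $t_k+\delta$.

\smallskip\noindent{\bf (d) Ends of the retained flights.}
At time $t_k$ the fans of layer $k$ are known, and we treat its rounds in order. In each round we first perform (d), then (e).

For each type of the round, go through the slabs in order. Choose $u_{\ft,s}$ with weight $(1+A\mu)^{-1}$. Choose the targets among the $n_{\ft,s}$ remaining flights, with weight $\binom{n_{\ft,s}}{u_{\ft,s}}^{-1}$. Each other flight becomes a projectile ending in this slab with weight $p_{e,s}/(1+p_{e,s})$, or continues with weight $1/(1+p_{e,s})$.

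\smallskip\noindent{\bf (e) Angles and partners.}
A target of an earlier round is \emph{available} if no projectile of an earlier round has chosen it. Let $u'_{\ft,s}$ be the number of available targets of type $\ft$ ending in slab $s$. Set $\theta:=\eta\mu\ell^6/J$. Let $b_{\ft,s}$ be the largest power of $e^\eta$ not exceeding
\[
\max\Big(1,\frac{n_{\ft,s}}{\max(u'_{\ft,s},\theta)}\Big).
\]
Then $1\leq b_{\ft,s}\leq AJ/\eta$ and $b_{\ft,s}u'_{\ft,s}\leq n_{\ft,s}$.

For each source $c$ of the round, choose a point of its fan. For each of its projectiles $e$, choose also a contact in slab $s_e$ with the line of an available target ending in that slab. This contact will be the collision which ends both flights. The weight is
\[
\cZ_c^{-1}\,{\bf 1}_{\Omega_c}\prod_{\rm projectiles}b\,\chi_e\,e^{\phi_e},
\]
where $b$ is the factor of the chosen target and $\cZ_c$ is the normalization. The event $\Omega_c$ imposes two conditions.
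\begin{itemize}
\item No retained line $e$ of $c$ has a contact with $\chi_e>0$, in a slab $s\leq\min(s_e,s_{e'})-2$, with a retained line $e'$ of an earlier round.
\item Each projectile has at most $C_\delta D$ contacts to choose from.
\end{itemize}
For the actual $\tilde Z$, the second condition follows from (R3). The first one holds as well. Such a contact would lead to an overlap of order $\eps$, whereas both particles stay within $\eps\sqrt\sigma$ of true spheres.

\subsection{Lower bound on the weight}\

\medskip\noindent{\bf Step 1. The choices (a), (b), (c).}
By $\log x\leq x-1$, the contribution of (a) to $\log\cW$ is at least
\[
\mu\big(\la\pi_0^\eps,g\ra-\la M,e^g-1\ra\big)-o(N).
\]
By Lemma~\ref{few}, that of (b) is at least $-C\alpha(N+\cK)-o_*(N)$, for fixed $\alpha$.

In (c), a wild flight has $j\leq\eps^{-C}$, since its length is $\lesssim1$ and a unit cube contains $\lesssim\eps^{-3}$ nonsingular collisions. There are at most $2\sqrt\sigma(N+\cK)$ wild flights, so their contribution is negligible.

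Consider a counted contact between tame flights. If both flights went on for a time $\eps^{1+4a}$, they would overlap by at least $\eps^{1+5a}/4\gg\eps\sqrt\sigma$, which is impossible. So one of them ends within this time, while the two true particles are at distance at most $3\eps$. By the hard core condition, each end accounts for a bounded number of contacts. Hence the sum of the integers $j$ is at most $C$ times the number of tame flights, and the contribution of (c) is $o_*(N)$.

\medskip\noindent{\bf Step 2. The targets.}
Fix $(\ft,s)$, and write $n=n_{\ft,s}$ and $u=u_{\ft,s}$. Let $u_r$ be the number of these targets available in round $r$, and let $w_r$ be the number chosen in that round. The binomial weight and the factors $b$ have product at least
\[
e^{-\eta u}\,\frac{u!}{\prod_r\max(u_r,\theta)^{w_r}}\,\cdot
\]
For $u_r-w_r<i\leq u_r$ we have $\max(u_r,\theta)\leq(i+\theta)(1+w_r/\theta)$. Using $\log(1+x)\leq\min(x,\sqrt x)$, the logarithm of this product is at least
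\[
-\eta u-2\sqrt{\theta u}-\sum_rw_r^2/\theta .
\]
The sum of $\theta$ over all $(\ft,s)$ is at most $C_\delta\eta N/\vartheta$. By the Cauchy--Schwarz inequality, the first two terms add up to $o_*(N)$.

The sum of the $w_r^2$ counts pairs of collisions whose targets have the same type, and whose projectiles have the same round. Before colours are drawn, there are at most $C_\delta NA\mu\ell^6$ candidate pairs. Except for $C_\delta N$ of them, they involve four distinct sources, and the colours then match with probability $J^{-2}$. The last term thus has total expectation at most $C_\delta AN/(\eta J)+o(N)$, and is $o_*(N)$ too.

\medskip\noindent{\bf Step 3. The normalizations.}
For a projectile $e$, let $X_e$ be the sum of $b\chi_ee^{\phi_e}$ over its possible contacts. On $\Omega_c$ it is bounded independently of $\ell$ and $\eps$. For a small enough constant $\kappa_0>0$, we therefore have on $\Omega_c$
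\[
X_e\leq e^{\eta/2}\kappa_0^{-1}\Big(1-\prod\big(1-\kappa_0b\chi_ee^{\phi_e}\big)\Big).
\]
Moreover ${\bf 1}_{\Omega_c}\leq\prod(1-\chi_e)$, where the product runs over the forbidden contacts. After expansion, $\cZ_c$ is bounded by a linear combination of at most four quantities of the form $P_c$.

In each round we apply Proposition~\ref{poisson}. The obstacles are the retained flights of earlier rounds which are present at time $t_k$. Each is marked by its final slab and, if it is an available target, by its factor $b$. The density condition is \eqref{sparse}.

Replace each $P_c$ by $e^{-\Lambda_c}$, and use $1-e^{-x}\leq x$ together with $b_{\ft,s}u'_{\ft,s}\leq n_{\ft,s}$. This gives
\[
\cZ_c\leq e^\eta\exp\Big(-\sum_{e\in c}\Lambda_e\Big)\prod_{\rm projectiles}p_{e,s_e}+{\rm err}_c,
\]
with $\lim_\ell\limsup_\eps N^{-1}\E\sum_c{\rm err}_c=0$. The main term is bounded below independently of $\ell$ and $\eps$, so we may take logarithms.

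The factors $p_{e,s_e}$ cancel those of (d). By (R2), $\chi_e=1$ at the retained collisions. By Lemma~\ref{few}, the sum of $\phi_e$ over these collisions is $\mu\la Q^\eps,\phi\ra+o_*(N)$. Using $1+p\leq e^p$ in (d), we arrive at
\begin{equation}\label{low}
\begin{aligned}
\log\cW\geq{}&\mu\big(\la\pi_0^\eps,g\ra-\la M,e^g-1\ra+\la Q^\eps,\phi\ra\big)\\
&-\sum_e\Big(\sum_{s\leq s_e\wedge\bar s}p_{e,s}-\Lambda_e\Big)-C\alpha(N+\cK)-o_*(N).
\end{aligned}
\end{equation}

\subsection{Identification of the collision term}
For a round $r$ of layer $k$, let $\pi^r$ be the space-time empirical measure, normalized by $\mu$, of the central lines of its retained flights. Each flight is counted from time $t_k+\delta$ until the end of slab $s_e-2$. Let $\pi^r_\ell$ be the average of $\pi^r$ over the cells, which are transported freely. Then $\pi^r_\ell\leq A$, and $\pi^r_\ell$ solves the free transport equation on each slab. Set
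\[
\cR^\eps:=\sum_{r'<r}B\,\pi^r(dt\,dx\,dv)\,\pi^{r'}_\ell(t,x,v_*)\,dv_*\,d\omega .
\]
We claim that the sum over $e$ in \eqref{low} equals $\mu\la\cR^\eps,e^\phi-1\ra+o_*(N)$. There are four errors to check.
\begin{itemize}
\item The terms $\eta$ contribute at most $C_\delta\eta N/\vartheta$.
\item The last two slabs of each flight $e$ contribute at most $C_A\vartheta N$.
\item Replacing $n_{\ft,s}$ by $n_{\ft,s+2}$ costs at most $C_D\vartheta N$, since \eqref{sparse} gives $\sum_e\bar\kappa_e({\bf 1}_s\chi_e,\fa)\leq C_D\vartheta$ for every cell.
\item Removing $\chi_e$ after time $t_k+\delta$ costs at most $C_A(N/D+\Theta)$.
\end{itemize}
All four are $o_*(N)$, by \eqref{order} and Lemma~\ref{few}.

Define
\[
I_\Phi(f_0,Q,\cR):=\max_{(g,\phi)\in\Phi}\Big\{\la f_0,g\ra-\la M,e^g-1\ra+\la Q,\phi\ra-\la\cR,e^\phi-1\ra\Big\}\geq0 .
\]
In each unit cube, choose the pair which achieves this maximum. Combining \eqref{W} and \eqref{low} with translation invariance, we obtain
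\begin{equation}\label{fin}
\E\,I_\Phi(\pi_0^\eps,Q^\eps,\cR^\eps)\leq N^{-1}H(\nu_\eps|\Pi)+C\alpha+o_*(1).
\end{equation}
We now take the limits \eqref{order}, extracting subsequences and using Fatou's lemma.

\smallskip\noindent\emph{The limit $\eps\to0$.}
By \eqref{ent} and the variational formula for the entropy, $f_0$ and $f$ have locally finite entropy, so they are functions. The measures $\pi^r$ converge jointly in law to functions $f^r$. These satisfy
\begin{equation}\label{dom}
\tilde f:=\sum_rf^r\leq f,\qquad f^r\leq f/J,\qquad\E\int_{x\in\square}(f-\tilde f)=o_*(1).
\end{equation}
The second bound is the law of large numbers for the colours. The third follows from Lemma~\ref{few}, since each retained flight has been shortened by at most $2\delta+2\vartheta$. For fixed $\ell$, $\cR^\eps$ depends continuously on the $\pi^r$ at absolutely continuous measures. So it converges to the same expression in the $f^r$.

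\smallskip\noindent\emph{The limit $\ell\to0$.}
The law of $f$ is fixed. By Skorokhod's theorem we may assume that almost surely $f$ converges in $L^1_{\rm loc}$. By \eqref{dom}, the $f^r$ then converge weakly in $L^1_{\rm loc}$. Their cell averages have the same weak limits.

These averages are bounded and solve the free transport equation on each slab. By the averaging lemma \cite{GLPS}, their integrals against continuous functions of $v_*$ are relatively compact in $L^2_{\rm loc}(dt\,dx)$. We can thus pass to the limit in the products. After symmetrization, the limit is a function $\cR$ with
\[
0\leq Q[f]-\cR=\tfrac12B\Big(ff_*-\tilde f\tilde f_*+\sum_rf^rf^r_*\Big),
\]
and \eqref{dom} still holds.

\smallskip\noindent\emph{The remaining limits.}
By \eqref{dom}, $Q[f]-\cR$ tends to zero in measure on bounded sets. Apply \eqref{fin} first with a set $\Phi$ containing $(0,-\psi)$, where $\psi\geq0$. By Fatou's lemma, $\E\la Q[f],1-e^{-\psi}\ra<\infty$. So $Q[f]$ is almost surely locally integrable. By dominated convergence, $Q[f]-\cR\to0$ in $L^1_{\rm loc}$, in probability.

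Letting finally $\alpha\to0$, we get for every $\Phi$
\[
\E\,I_\Phi(f_0,Q,Q[f])\leq\liminf_{\eps\to0}N^{-1}H(\nu_\eps|\Pi).
\]
Let $\Phi$ increase to a countable dense set. The variational formula for $\Ent$ and monotone convergence give \eqref{ineq}. Theorem~\ref{main} is proved. \qed

\section{Kinetic and hydrodynamic limits}\label{S7}

\subsection{Proof of Corollary~\ref{cor}}
The empirical measures satisfy \eqref{balance} up to an error whose mean is $O(\eps)$. The velocity weights in \eqref{K} allow us to pass to the limit in the collision term. Averaging over translations, \eqref{ineq} becomes
\[
\E I\leq\liminf\mu^{-1}H(\nu_\eps|\Pi).
\]
In case (i) this forces $\Ent(Q|Q[f])=0$. Hence $Q[f]=Q$, which is a finite measure.

For (ii), let $E_\eps$ be the event under consideration. We may assume that $-\mu^{-1}\log\mathbb P_\eps(E_\eps)$ has a finite limit $h$. Since $\Pi(\cD)\geq e^{-C\eps N}$, the law $\nu_\eps:=\mathbb P_\eps(\cdot|E_\eps)$ satisfies \eqref{hyp}, with entropy $\mu h+o(N)$. Its limits belong to $\mathbf F$ almost surely. Therefore $\inf_{\mathbf F}I\leq\E I\leq h$. \qed

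\subsection{Proof of Theorem~\ref{hydro}}
Steps 2--4 follow the relative entropy method \cite{Yau,OVY}, and \cite{LM} for the low Mach number regime.

\medskip\noindent{\bf Step 1. Local equilibrium.}
Extract a limit in law $(s,\xi,f,Q)$. It is invariant under translations of $(f,Q)$ in time and space.

Fix an integer $T$. The law of the gas at a uniform time in $[0,SL-T]$ has entropy at most $KN$, by convexity. Starting from this law, $\E\cK_T\leq C_TN$. This follows from \eqref{hyp2}, the flights cut by the ends of the time window being controlled by $\int_0^1\log^2r\,dr<\infty$.

By Theorem~\ref{main} and stationarity, the mean of $\Ent_\square(Q|Q[f])$ over a unit time interval is at most $K/T$. As $T$ is arbitrary,
\[
Q=\tfrac12Bff_* .
\]
The assumptions \eqref{hyp2} are invariant under time reversal. Reversal sends a collision $(v,v_*,\omega)$ to $(-v',-v'_*,\omega)$, and $f(v)$ to $f(-v)$. The same argument therefore gives
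\[
Q=\tfrac12Bf'f'_* .
\]
So $ff_*=f'f'_*$ almost everywhere. The nonnegative solutions of this equation with finite mass and energy are the Maxwellians and zero (see \cite{CIP}). This proves (i).

\medskip\noindent{\bf Step 2. Evolution of the relative entropy.}
Let $P:=(\partial_s+v\cdot\nabla_\xi)\log M_s$. At fixed $\xi$, $\log M_s$ is a collision invariant. A collision thus changes $\sum_i\log M_s$ by at most $C(\eps/L)(1+|v_c|^2+|v_{c*}|^2)$. By Liouville's theorem and \eqref{hyp2},
\begin{equation}\label{dh}
h_\eps(s_1)=h_\eps(0)-\int_0^{s_1}\E_\eps\frac1N\sum_iP\big(s,x_i(sL)/L,v_i(sL)\big)\,ds+O(\eps).
\end{equation}
The functions $h_\eps$ are uniformly bounded, by conservation of entropy and energy. Let $\bar h:=\limsup h_\eps$.

Given $s_1$, extract a limit as in Step 1 along a subsequence achieving $\bar h(s_1)$. Write $\mathbf E$ for $S$ times the expectation on $\{s\leq s_1\}$, combined with the average over $(t,x)$ in a unit cube. Let $\mathsf H:=\Ent\big(f(t,x,\cdot)|M_s(\xi,\cdot)\big)$. Apply \eqref{ent} at each time, with the product measure defined by $M_s$ as reference, and with a finite choice of test functions in each unit cube. This gives
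\begin{equation}\label{lsc}
\mathbf E\,\mathsf H\leq\int_0^{s_1}\bar h\,ds .
\end{equation}

\medskip\noindent{\bf Step 3. Incompressible flows.}
Using \eqref{IE}, one finds
\[
P=m\,\nabla u:(v-mu)^{\otimes2}+m^3q(s,\xi),
\]
where $q$ is bounded. Both $P$ and the first term have zero mean under $M_s$, hence so does $q$. By \eqref{ent}, the last term contributes at most $Cm^3\sqrt{h_\eps}\leq C(mh_\eps+m^5)$ to the integrand of \eqref{dh}.

Again by \eqref{ent}, the velocities $|v|>R$ contribute at most $Cm(h_\eps+o_R(1))$ to the first term. We let $\eps\to0$, then $R\to\infty$.

Let $f$ be a Maxwellian with density $\tilde\rho$ and mean velocity $\tilde u$. Since $\nabla\cdot u=0$,
\[
\Big|\int f\,\nabla u:(v-mu)^{\otimes2}\,dv\Big|\leq C\tilde\rho\,|\tilde u-mu|^2\leq C\,\mathsf H .
\]
With \eqref{lsc}, we obtain $\bar h(s_1)\leq Cm\int_0^{s_1}\bar h\,ds+Cm^5s_1$. Gronwall's lemma gives (ii).

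\medskip\noindent{\bf Step 4. Compressible flows.}
By \eqref{CE}, $P$ is a cubic polynomial in $v$, orthogonal to $1,v,|v|^2$ in $L^2(M_s\,dv)$. Assumption \eqref{tail} allows us to pass to the limit in \eqref{dh}.

Let $f$ be a Maxwellian. If $\mathsf H$ is below a small constant, the parameters of $f$ are within $C\sqrt{\mathsf H}$ of those of $M_s$. By orthogonality, $|\int fP\,dv|\leq C\mathsf H$. Otherwise $\int f(1+|v|^2)\,dv\leq C\mathsf H$. In both cases, for $R\geq1$,
\[
\Big|\int fP\,dv\Big|\leq CR\,\mathsf H+Ce^{-c_0R/2}\int fe^{c_0|v|}\,dv .
\]
With \eqref{tail} and \eqref{lsc}, this yields
\[
\bar h(s_1)\leq CR\int_0^{s_1}\bar h\,ds+Ce^{-c_0R/2} .
\]
If $\bar h=0$ on $[0,s_0]$, Gronwall's lemma gives $\bar h(s)\leq Ce^{CR(s-s_0)-c_0R/2}$. Letting $R\to\infty$, we find that $\bar h=0$ on $[0,s_0+c_0/(4C)]\cap[0,S]$. Finitely many iterations give (iii). \qed

\end{document}
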